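\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}[1]{\lVert#1\rVert_{\mathrm{lo}}}
\newcommand{\hi}[1]{\lVert#1\rVert_{\mathrm{hi}}}
\newcommand{\step}[2]{\par\medskip\noindent\textsc{Step #1.} \textit{#2}\par\smallskip}

\begin{document}

\title{Robust non-existence of Birkhoff sections in higher dimensions}
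\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed contact manifold of dimension at least $5$ has a $C^7$-open and $C^0$-dense set of contact forms whose Reeb flows admit no Birkhoff section. The same holds for closed hypersurfaces in symplectic manifolds of dimension at least $6$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Since Poincar\'e and Birkhoff \cite{Bir17}, a basic way to study a flow on a $3$-manifold has been to find a transverse surface which is bounded by closed orbits and meets every orbit. For Reeb flows, the existence problem for such surfaces has recently been solved. Hofer-Wysocki-Zehnder \cite{HWZ98} found them on strictly convex energy levels in $\R^4$. Building on Colin-Dehornoy-Rechtman \cite{CDR23}, Colin-Dehornoy-Hryniewicz-Rechtman \cite{CDHR24} and Contreras-Mazzucchelli \cite{CM22} found them for $C^\infty$-generic contact forms on any closed $3$-manifold. Finally, Cristofaro-Gardiner and Edtmair \cite{CGE26} removed the genericity assumption.

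This paper concerns closed contact manifolds of dimension $2n+1\geq5$. By Giroux's work on open books \cite{Gir02}, each of them has some Reeb flow with a global hypersurface of section, and Moreno-van Koert \cite{MvK22} found such hypersurfaces in the spatial restricted three-body problem. The boundary of a section is now an invariant submanifold of codimension two, and as observed in \cite{MvK22}, such submanifolds tend to be unstable. However, the instability of a given section leaves the main existence question open, since a small perturbation might also create a new and very complicated one. \emph{Can every Reeb flow be smoothly approximated by flows with a section?} We show that the answer is no on every closed contact manifold of dimension at least $5$, even for the following very weak notion of section.

Manifolds, immersions, forms and vector fields are smooth throughout, and contact structures are cooriented.

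\begin{definition}\label{defn:section}
Let $X$ be a vector field on a closed manifold $M^{2n+1}$. A \emph{binding} of $X$ is an immersion $\iota:B\to M$ of a closed $(2n-1)$-manifold to which $X$ is tangent. A \emph{Birkhoff section} of $X$ is an immersion $\iota:S\to M$ of a compact $2n$-manifold such that $\iota|_{\p S}$ is a (possibly empty) binding, $\iota$ is transverse to $X$ on $S\setminus\p S$, and every orbit meets $\iota(S)$.
\end{definition}

A binding need not be embedded, connected or contact, and it need not bound. No bound on return times is imposed. In particular, the definition covers the global hypersurfaces of section of \cite{MvK22} and the pages of adapted open books, rational or not.

\begin{theorem}\label{thm:main}
Let $\alpha$ be a contact form on a closed manifold $M$ of dimension $2n+1\geq5$, let $O\subset M$ be a nonempty open set, and let $\eps>0$. There is a positive function $f$, with $|f-1|<\eps$ and $f=1$ outside $O$, such that no vector field $X$ sufficiently $C^6$-close to the Reeb field of $f\alpha$ has a Birkhoff section.

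More precisely, every such $X$ has two closed orbits which, oriented by $X$, bound a singular annulus that misses every binding of $X$.
\end{theorem}

\begin{cor}\label{cor:main}
Suppose $n\geq2$.
\begin{enumerate}
\item For any contact structure on a closed $(2n+1)$-manifold, the defining contact forms whose Reeb flows have no Birkhoff section contain a $C^7$-open and $C^0$-dense set.
\item In any symplectic $(2n+2)$-manifold, the closed cooriented hypersurfaces whose characteristic flows have no Birkhoff section contain a $C^7$-open and $C^0$-dense set.
\end{enumerate}
\end{cor}

\begin{remark}
The field $X$ in Theorem~\ref{thm:main} need not be Reeb or volume preserving. The annulus also prevents any circle-valued function on the complement of a binding from increasing strictly along orbits. Hence open books with normal crossing bindings are excluded as well.
\end{remark}

Here is the plan of the proof. We place the geodesic flow of a closed hyperbolic $n$-manifold inside $O$, as an invariant set of codimension two with saddle-type normal dynamics. It persists as a hyperbolic set $\Lambda$ containing the required annulus, so the task is to keep all bindings away from $\Lambda$. The difficulty is that their geometry has no a priori bound. We prove in Section~\ref{sec:binding} that along unstable directions the dynamics supplies such a bound: a binding contains almost straight arcs of a fixed length, along which its tangent planes are almost polynomial of degree four. These data form a compact finite-dimensional family. In Section~\ref{sec:split} we make every such arc cross the stable set of $\Lambda$ many times. Each crossing imposes a condition on the tangent planes, and there are more crossings than parameters. This leaves only bindings which contain all of $\Lambda$, and a small rotation along one closed orbit removes them in Section~\ref{sec:final}.

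We know of no earlier open set of Reeb flows without Birkhoff sections, but several ingredients have a history. The homological obstruction goes back to Schwartzman \cite{Sch57}. The scarcity of invariant submanifolds is the theme of work of Zeghib \cite{Zeg95} on Anosov systems and of Murphy-Wilhelm \cite{MW19} on totally geodesic submanifolds. Persistent invariant sets were used to prove non-density results by Chaidez \cite{Cha24} for convex hypersurfaces and by Cardona-Gironella \cite{CG24} for stable ones. Our polynomial approximation is an elementary relative of the normal forms of Guysinsky-Katok \cite{GK98}, and the crossings come from a Poincar\'e-Melnikov splitting of separatrices.

\begin{remark}
We make no claim about convex energy levels or about sections of low regularity. We also do not know whether the open sets in Corollary~\ref{cor:main} can be taken $C^\infty$-dense.
\end{remark}

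\section{Basics on the local model}\label{sec:model}

\subsection{A geodesic flow in a Darboux ball}

Fix $n\geq2$.

\begin{lemma}\label{lem:Q}
There is a closed connected hyperbolic $n$-manifold $Q$, with $TQ\otimes\mathbb C$ trivial, which contains a primitive closed geodesic $\gamma$ with a parallel unit normal field $\mathbf w$.
\end{lemma}

\begin{proof}
For $n=2$ any orientable hyperbolic surface will do. Suppose $n\geq3$. The $\mathbb Z[\sqrt2]$-points of the orthogonal group of $x_1^2+\dots+x_n^2-\sqrt2x_0^2$ give a cocompact lattice $\Gamma_n\subset SO_0(n,1)$. It has a neat subgroup $\Gamma$ of finite index, so no element of $\Gamma$ has a nontrivial root of unity as an eigenvalue \cite{Bor69}. Every closed hyperbolic manifold has a stably parallelizable finite cover \cite{DS75,Sul79}, so we can assume that $Q=\Gamma\backslash\mathbb H^n$ is stably parallelizable. Then $TQ\otimes\mathbb C$ is stably trivial, and hence trivial for dimensional reasons.

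The rotational part of a nontrivial element of $\Gamma\cap\Gamma_{n-1}$ has eigenvalue $1$. Therefore the rotational part of its primitive root in $\Gamma$ has a root of unity as an eigenvalue, and this eigenvalue is $1$ by neatness. Take $\gamma$ to be the corresponding geodesic.
\end{proof}

Let $N$ be the unit tangent bundle of $Q$, with its canonical contact form $\beta$. The Reeb field $R$ of $\beta$ generates the geodesic flow $\phi_R^t$. On the $(u,s)$-plane put $\lambda=\frac12(u\,ds-s\,du)$.

\begin{lemma}\label{lem:model}
Let $\alpha$ be a contact form on a $(2n+1)$-manifold $O$. There are a closed disk $D\subset\R^2$, a function $h:D\to\R$, a number $a>0$ and an embedding $N\times D\subset O$ such that the following hold.
\begin{itemize}
\item[(M1)] $h=us$ on $[-10a,10a]^2\subset D$, and $h^{-1}(0)$ is a figure eight in the interior of $D$ on which the origin is the only critical point.
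\item[(M2)] $\alpha_0\coloneqq(1+h)\beta+\lambda$ is a contact form whose Reeb field is a positive multiple of
\[
Y\coloneqq R+h_s\p_u-h_u\p_s .
\]
\item[(M3)] $\alpha=c\kappa\alpha_0$ on $N\times D$, where $c>0$ is a constant and the function $\kappa$ can be made as $C^0$-close to $1$ as we wish.
\end{itemize}
\end{lemma}

\begin{proof}
By the $h$-principle for Legendrian immersions \cite{EM02} and general position, a closed $n$-manifold with trivial complexified tangent bundle has a Legendrian embedding in any Darboux ball. Embed $Q$ in $O$ in this way. By the strict Legendrian neighborhood theorem \cite[Theorem 6.2.2]{Gei08}, we have $\alpha=dz+p\,dq$ near $Q$. Away from $p=0$ this reads $\alpha=r(\beta+dz/r)$, where $r=|p|$.

Choose an embedding $\psi$ of a small disk $D_0$ into the $(r,z)$-half-plane, close to the origin, with $\psi^*(dz/r)=\lambda+dG$. The map $(q,x)\mapsto(\phi_R^{-G(x)}q,\psi(x))$ embeds $N\times D_0$ in $O$, and it pulls $\alpha$ back to $\beta+\lambda$ times a positive function on $D_0$.

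Let $k(t)$ vanish for $t\leq1$, have positive derivative for $t>1$, and satisfy $k(2)>1/2$. For $x=(u,s)$ put $h_0(x)=us-|x|^2k(|x|)$. Its zero set is a figure eight, regular away from the origin. For small $r_0>0$ set
\[
h(x)=r_0^2h_0(x/r_0),\qquad D=\{|x|\leq3r_0\},\qquad a=r_0/20 .
\]
This gives (M1). The kernel of $d\alpha_0=dh\wedge\beta+(1+h)d\beta+du\wedge ds$ is spanned by $Y$, and $\alpha_0(Y)=1+O(r_0^2)$. This gives (M2). Finally, $x\mapsto x/\sqrt{1+h(x)}$ embeds $D$ in $D_0$ and pulls $\beta+\lambda$ back to $\alpha_0/(1+h)$. Letting $r_0$ be small gives (M3).
\end{proof}

We will modify contact forms by the following standard operation. Let $[t_1,t_2]\times\Sigma$ be a Reeb flow box, so that the contact form is $dt+\theta$ with $d\theta$ symplectic on $\Sigma$. Let $G(t,x)$ be $C^\infty$-small and compactly supported in the interior of the box. Then $(1+G)dt+\theta$ is a contact form whose Reeb field is parallel to $\p_t+V_t$, where $i_{V_t}d\theta=dG_t$. Thus the passage through the box is changed by the Hamiltonian diffeomorphism generated by $G$. We call this \emph{inserting} the diffeomorphism.

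\subsection{The hyperbolic set}\label{subsec:hyp}

\emph{From now on $M$ is any closed $(2n+1)$-manifold containing $N\times D$, and $X$ is a vector field on $M$.} Put
\[
U=N\times[-a,a]^2,\qquad U'=N\times[-10a,10a]^2 .
\]
On $U'$ we have $Y=R+u\p_u-s\p_s$. Closeness of $X$ to $Y$ will always refer to the $C^6$-distance on $U'$. Write $W^u$ (resp.\ $W^s$) for the set of points whose backward (resp.\ forward) $X$-orbit stays in $U$, and put $\Lambda=W^u\cap W^s$.

For $X=Y$ we have $W^u=\{s=0\}$ and $W^s=\{u=0\}$, and $\Lambda=N\times\{0\}$ is a locally maximal hyperbolic set. For $X$ close to $Y$, structural stability and the stable manifold theorem \cite{FH19,KH95} give the following facts, together with their time reversals.
\begin{itemize}
\item[(H1)] $\Lambda$ is hyperbolic. There is a homeomorphism $N\to\Lambda$ taking oriented orbits to oriented orbits, and taking the weak unstable leaves of the geodesic flow to the intersections of $\Lambda$ with its weak unstable manifolds.
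\item[(H2)] Each $y\in W^u$ lies on a weak unstable manifold of $\Lambda$. Its tangent space defines an $n$-plane $E^u(y)\subset T_yM/\R X$, which depends continuously on $(X,y)$. As $X\to Y$, the set $W^u$ lies in arbitrarily small neighborhoods of $\{s=0\}$.
\item[(H3)] The closure of any weak unstable manifold of $\Lambda$ contains $W^u$.
\end{itemize}
Here (H3) holds because the weak unstable leaves of the geodesic flow are dense and local unstable manifolds vary continuously.

Moreover, $X$ points out of $U$ along $|u|=a$ and into $U$ along $|s|=a$. This gives one more fact, which also has a time reversal.
\begin{itemize}
\item[(H4)] $U\setminus W^s$ is the disjoint union of two relatively open sets, formed by the points whose forward orbits first leave $U$ through $u=a$ and through $u=-a$. Hence every path in $U$ joining the two sets meets $W^s$.
\end{itemize}

\section{Bindings near the hyperbolic set}\label{sec:binding}

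In this section $X$ is close to $Y$ and $\iota:B\to M$ is a binding of $X$. The field $X$ lifts to $B$, so $\iota(B)$ is compact and invariant. For $b\in B$ with $\iota(b)\in U'$, write
\[
T_b\coloneqq d\iota(T_bB)/\R X\subset T_{\iota(b)}M/\R X .
\]
This is a subspace of codimension two in a space of dimension $2n$.

\begin{lemma}\label{lem:dim}
If $\iota(b)\in W^s$, then $\dim(T_b\cap E^s)\geq n-1$. If $\iota(b)\in W^u$, then $\dim(T_b\cap E^u)\geq n-1$.
\end{lemma}

\begin{proof}
We prove the first statement, the second being its time reversal. If it fails, then $T_b+E^s$ has dimension $2n$. So $\iota(B)$ contains an $n$-disk through $y=\iota(b)$ transverse to the weak stable manifold of $y$. By the inclination lemma, that is, the convergence of the graph transform \cite[\S6.2]{KH95}, the closure of the forward orbit of this disk contains the local unstable manifold of every $\omega$-limit point of $y$. Hence $\iota(B)$ contains a whole weak unstable manifold, and by (H3) it contains $W^u$.

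Since $B$ has codimension two, a generic path in $U$ from $s=-a$ to $s=a$ misses $\iota(B)$. This contradicts the time reversal of (H4).
\end{proof}

\subsection{Linear charts}

The oriented frame bundle of $Q$ is $\Gamma\backslash SO_0(n,1)$, and $N$ is its quotient by $SO(n-1)$. The geodesic flow is induced by right multiplication by a one-parameter group $\mathbf a_t$, and the horospherical subgroups satisfy
\[
\mathbf a_{-t}\,\mathbf n^\pm(x)\,\mathbf a_t=\mathbf n^\pm(e^{\pm t}x),\qquad x\in\R^{n-1}.
\]
Given $y=(q,u,s)\in U$ and a frame $\mathbf k$ over $q$, define a \emph{chart at $y$} on a ball in $\R^{2n}=\R^n\times\R^n$ by
\[
\Phi(x,u';x',s')=\big([\mathbf k\,\mathbf n^+(x)\,\mathbf n^-(x')],\,u+u',\,s+s'\big).
\]
Fix $0<\rho\leq\min(1,a/20)$ so small that every chart embeds the ball of radius $10\rho$ transversally to $Y$. One more smallness condition on $\rho$, depending only on the model, is imposed in Section~\ref{subsec:test}.

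The derivative $D\Phi(0)$ identifies $T_yM/\R X$ with $\R^{2n}$. The resulting Euclidean norm and the coordinate $u'$ do not depend on the frame. For $X=Y$ and $y\in W^u$ we have $E^u(y)=\R^n\times0$. Furthermore, in the charts given by $\mathbf k$ and $\mathbf k\mathbf a_1$, the time-one map of $Y$ is the linear map
\[
L=\operatorname{diag}(e\,I_n,\,e^{-1}I_n).
\]

Now suppose $y=\iota(b)\in W^u$. For integers $j\leq0$, let $b_j\in B$ be the time-$j$ image of $b$. Choose charts $\Phi_j$ at $\iota(b_j)$ inductively, taking the frame $\mathbf k_j$ as close as possible to $\mathbf k_{j+1}\mathbf a_{-1}$. Sliding along $X$ from one chart to the next gives maps $F_j$ on the ball of radius $3\rho$ with
\begin{equation}\label{eq:delta}
F_j(0)=0,\qquad \lVert F_j-L\rVert_{C^6}\leq\delta ,
\end{equation}
where $\delta\to0$ as $X\to Y$, uniformly in $y$ and $j$.

A \emph{$B$-curve at time $j$} is a curve $c:[-\ell,\ell]\to\R^{2n}$ with $c(0)=0$, together with a lift of $\Phi_j\circ c$ to $B$ through $b_j$. Along it, the tangent spaces of $B$ determine codimension two subspaces of $\R^{2n}$. A \emph{conormal form} along $c$ is a smooth family of decomposable $2$-forms $\sigma(t)\in\bigwedge^2(\R^{2n})^*$ with these kernels. We use the same terms in any hypersurface transverse to $X$. Sliding along $X$ preserves $B$-curves and conormal forms.

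\subsection{Straightening}

The point of the next lemma is that the required closeness of $X$ to $Y$ does not depend on the binding.

\begin{lemma}\label{lem:straight}
For every $\eps>0$, the following holds for all $X$ sufficiently close to $Y$. Let $\iota:B\to M$ be a binding, let $\iota(b)\in W^u$, and let $v\in T_b\cap E^u$ be a unit vector. Then for every sufficiently large $J$ there are $B$-curves $c_j:[-\rho,\rho]\to\R^{2n}$ at the times $-J\leq j\leq0$, and numbers $\mu_j>2$, such that:
\begin{enumerate}
\item $|c_j|\leq2\rho$ and $c_{j+1}(t)=F_j(c_j(t/\mu_j))$;
\item $c_0'(0)=v$ and $|c_0''|\leq\eps$;
\item some conormal form along $c_0$ is uniformly $\eps$-close to a polynomial $\mathbf p:\R\to\bigwedge^2(\R^{2n})^*$ of degree at most $4$ and of norm one.
\end{enumerate}
Here we use any fixed Euclidean norm on the space of such polynomials.
\end{lemma}

\begin{proof}
Assume $\eps\leq1$. The letter $C$ denotes constants independent of $X$, $B$ and $\eps$.

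\step{1}{Straighten a curve.}

Transport $v$ backwards and normalize it, obtaining unit vectors $v_j\in T_{b_j}\cap E^u$. Put $\mu_j=|DF_j(0)v_j|$. By (H2) and \eqref{eq:delta}, all $\mu_j$ are as close to $e$ as we wish.

Say that a curve $c:[-\ell,\ell]\to\R^{2n}$ with $c(0)=0$ and $|c'(0)|=1$ has \emph{type} $(\ell,k)$ if
\[
\ell\leq\rho,\qquad k\geq\eps,\qquad \ell k\leq1,\qquad |c^{(i)}|\leq k^{i-1}\quad(2\leq i\leq5).
\]
Such a curve satisfies $|c'|\leq2$ and $|c|\leq2\rho$. In the chain rule for $(F_j\circ c)^{(i)}$, a term involving $D^lF_j$ with $l\geq2$ is bounded by $C\delta k^{i-l}$. Hence, for $\delta$ small in terms of $\eps$,
\[
|(F_j\circ c)^{(i)}|\leq(e+C\delta\eps^{-4})k^{i-1}\leq3k^{i-1}\qquad(2\leq i\leq5).
\]
Since $\mu_j\geq5/2$, we have $3\mu_j^{-i}\leq2^{1-i}$. So $t\mapsto F_j(c(t/\mu_j))$ restricts to a curve of type
\[
\big(\min(2\ell,\rho),\ \max(k/2,\eps)\big).
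\]

By the compactness of $B$ and of the family of charts, there is a type $(\ell_0,k_0)$, which depends on $\iota$ but not on $j$, such that each $v_j$ is the initial velocity of a $B$-curve of this type. After a number $J_0$ of steps, independent of the starting time, the type becomes $(\rho,\eps)$, and it stays so. Starting at time $-J-J_0$ gives (1) and (2), with all $c_j$, $j\geq-J$, of type $(\rho,\eps)$.

\step{2}{Straighten the conormal form.}

Let $\sigma_{-J}$ be a conormal form along $c_{-J}$ of pointwise norm one. The lift of $c_{-J}$ to the compact manifold $B$ has bounded derivatives up to order five. Thus the $C^5$-norm of $\sigma_{-J}$ has a bound which depends on $\iota$ but not on $J$. Push it forward by
\[
\sigma_{j+1}(t)=A_j(t)\,\sigma_j(t/\mu_j),\qquad A_j(t)=\big(DF_j(c_j(t/\mu_j))^{-1}\big)^* .
\]
By \eqref{eq:delta} and Step 1, $\lVert A_j-A\rVert_{C^5}\leq C\delta$, where $A=(L^{-1})^*$. The operator $A$ splits $\bigwedge^2(\R^{2n})^*$ into orthogonal eigenspaces with eigenvalues $e^w$, $w\in\{-2,0,2\}$. Write $\sigma^w$ for the components of $\sigma$ and set
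\[
\lo{\sigma}=\max_w\max_{0\leq i\leq w+2}|\p_t^i\sigma^w(0)|,\qquad
\hi{\sigma}=\max_w\max_{w+3\leq i\leq5}\ \sup_{|t|\leq\rho}|\p_t^i\sigma^w(t)| .
\]
Their maximum $\lVert\sigma\rVert$ is equivalent to the $C^5$-norm.

The operation $\sigma\mapsto A\sigma(\cdot/\mu)$ multiplies $\p_t^i\sigma^w$ by $e^w\mu^{-i}$. At $\mu=e$ this factor is at least $e^{-2}>0.13$ when $i\leq w+2$, and at most $e^{-3}<0.06$ when $i\geq w+3$. So for $X$ close enough to $Y$,
\begin{align*}
\lo{\sigma_{j+1}}&\geq0.13\,\lo{\sigma_j}-0.01\,\eps\lVert\sigma_j\rVert,\\
\hi{\sigma_{j+1}}&\leq0.06\,\hi{\sigma_j}+0.01\,\eps\lVert\sigma_j\rVert,\\
|\sigma_{j+1}(0)|&\geq0.13\,|\sigma_j(0)| .
\end{align*}
The first two inequalities show that the cone $\{\hi{\sigma}\leq\eps\lo{\sigma}\}$ is preserved. They also show that $\hi{\sigma_{j+1}}\leq0.07\hi{\sigma_j}$ whenever $\sigma_j$ is outside the cone.

If $\sigma_0$ is outside the cone, then so are all its predecessors, and
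\[
0.13^J\leq|\sigma_0(0)|\leq3\lo{\sigma_0}\leq3\eps^{-1}\,0.07^J\,\hi{\sigma_{-J}} .
\]
This is impossible for large $J$. Hence $\hi{\sigma_0}\leq\eps\lo{\sigma_0}$.

Let $\mathbf p$ be the sum of the Taylor polynomials of degree $w+2$ of the components $\sigma_0^w$. Its norm is comparable to $\lo{\sigma_0}$, and $|\sigma_0-\mathbf p|\leq3\hi{\sigma_0}$. Dividing by the norm of $\mathbf p$ proves (3) with $C\eps$ in place of $\eps$, which suffices.
\end{proof}

\section{Splitting the separatrices}\label{sec:split}

For a small $\eta\in(0,a^2)$, consider the exit and entrance sections
\[
\Sigma=\{|u|=a,\ |h|<\eta\}\cap U,\qquad \Sigma'=\{|s|=a,\ |h|<\eta\}\cap U .
\]
Each consists of two copies of $N\times(-\eta,\eta)$, with $h$ as the second coordinate. The form $d\alpha_0$ restricts on $\Sigma$ to the symplectic form $\omega=d((1+h)\beta)$. Following $Y$ around the two loops of the figure eight gives a diffeomorphism
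\[
P:\Sigma\to\Sigma',\qquad P(q,h)=(\phi_R^{\tau(h)}q,\,h),
\]
where the travel time $\tau$ may also depend on the loop.

Put $\Sigma_0=\Sigma\cap\{h=0\}\cong N\sqcup N$, and let $\Lcal\subset T\Sigma_0$ be the weak stable distribution of the geodesic flow. It is Lagrangian for $\omega$. For the field $Y$, the map $P$ takes $\Sigma_0$ to $W^s\cap\Sigma'$ and $\Lcal$ to $E^s$. Here and below we identify the tangent space of a transversal with the quotient of $TM$ by the flow direction.

\subsection{Test arcs}\label{subsec:test}

We first describe the possible limits of the data in Lemma~\ref{lem:straight}. Let $\Pcal$ be the closed manifold of triples $z=(\Phi,v,\mathbf p)$, where $\Phi$ is a chart at a point of $\Sigma_0$, $v\in\R^n\times0$ is a unit vector, and $\mathbf p:\R\to\bigwedge^2(\R^{2n})^*$ is a polynomial of degree at most $4$ and norm one.

The arc $\Phi(tv)$, $|t|\leq\rho$, lies in $\{s=0,\ u\neq0\}$. Sliding along $Y$ for a short time gives a local diffeomorphism $\Pi_z$ from a neighborhood of the segment $\{tv\}\subset\R^{2n}$ to $\Sigma$. Define
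\[
c_z(t)=\Pi_z(tv)\in\Sigma_0,\qquad \sigma_z(t)=(\Pi_z)_*\mathbf p(t)\in\textstyle\bigwedge^2T^*_{c_z(t)}\Sigma .
\]
We take $\rho$ small enough that all the arcs $c_z$ are embedded. Note that $\sigma_z$ vanishes for at most four values of $t$.

Put $m=\dim\Pcal+5$ and fix disjoint nondegenerate closed intervals $I_1,\dots,I_m\subset(-\rho,\rho)$.

\begin{lemma}\label{lem:generic}
There are diffeomorphisms $g$ of $\Sigma$, generated by arbitrarily $C^\infty$-small compactly supported Hamiltonians, such that the following hold for every $z\in\Pcal$.
\begin{itemize}
\item[(G1)] The function $h\circ g\circ c_z$ takes both signs on each $I_i$.
\item[(G2)] At most $\dim\Pcal$ of the intervals $I_i$ contain a point $t$ such that
\[
\sigma_z(t)\notin\R\omega,\qquad g(c_z(t))\in\Sigma_0,\qquad (g_*\sigma_z(t))|_{\Lcal}=0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We arrange the two conditions in turn.

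\step{1}{Create the crossings.}

Fix an integer $k>\dim\Pcal$ and a finite-dimensional space of functions $\zeta$ on $\Sigma_0$ which realizes all $(k+1)$-jets at all points. Consider the two functions
\begin{equation}\label{eq:two}
(\zeta\circ c_z)'\qquad\text{and}\qquad(R\zeta)\circ c_z .
\end{equation}
For fixed $(z,t)$, the $k$-jet at $t$ of either function depends linearly and surjectively on $\zeta$, because $c_z$ is an immersion and $R$ has no zeros. Its vanishing is therefore a condition of codimension $k+1>\dim\Pcal+1$ on $(\zeta,z,t)$. By Sard's theorem we can choose $\zeta$ so that neither jet ever vanishes. Then, for every $z$, each $I_i$ has a subinterval on which both functions in \eqref{eq:two} are nowhere zero. The same subinterval works for nearby $z$.

Put $G=\sin(\Theta\zeta)$, so that $RG=\Theta\cos(\Theta\zeta)R\zeta$. By the compactness of $\Pcal$, for a large constant $\Theta$ the function $RG$ takes both signs on every arc $c_z(I_i)$. Its maximum and minimum on these arcs are uniformly bounded away from zero.

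Extend $G$ to $\Sigma$ with compact support. Its Hamiltonian field $V$ satisfies $dh(V)=\omega(V,R)=RG$. So its time-$t_0$ map $g_0$ satisfies $h\circ g_0=t_0RG+O(t_0^2)$ on $\Sigma_0$. Hence (G1) holds for $g_0$ when $t_0>0$ is small, and then also for all maps $C^0$-close to $g_0$.

\step{2}{Count the conditions at the crossings.}

The configurations $(g_0c_z(t_1),\dots,g_0c_z(t_m))$, with $z\in\Pcal$ and $t_i\in I_i$, form a compact family of $m$-tuples of distinct points. Choose a finite-dimensional space $\Hcal$ of compactly supported functions on $\Sigma$ which realizes all $m$-tuples of $2$-jets at each configuration. For $H\in\Hcal$, let $g_H$ be $g_0$ followed by the time-one map of $H$.

Let $\Gcal\to\Sigma$ be the bundle of Lagrangian planes, whose fibers have dimension $d=n(n+1)/2$. The lift of a Hamiltonian field to a point of $\Gcal$ depends only on the $2$-jet of the Hamiltonian, and such lifts span the tangent space. So there is a ball $\Hcal_0\subset\Hcal$ about zero on which
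\begin{equation}\label{eq:submersion}
H\longmapsto(Dg_H(\ell_1),\dots,Dg_H(\ell_m))\in\Gcal^m
\end{equation}
is a submersion, for all $z$, all $t_i\in I_i$ and all Lagrangian planes $\ell_i$ at $c_z(t_i)$. The distribution $\Lcal$ is a submanifold of $\Gcal$ of codimension $d+1$.

Fix $m'=\dim\Pcal+1$ of the indices. The tuples $(z,(t_i,\ell_i)_i)$ over these indices form a manifold of dimension $\dim\Pcal+m'(d+1)$. Let $Z$ be the subset on which
\[
\sigma_z(t_i)\notin\R\omega\quad\text{and}\quad\sigma_z(t_i)|_{\ell_i}=0\qquad\text{for each }i .
\]
We claim that $Z$ lies in countably many submanifolds of codimension $m'$. A $2$-form which vanishes on every Lagrangian plane vanishes on every $\omega$-orthogonal pair of vectors, so it is a multiple of $\omega$. Hence, in a local symplectic trivialization and an affine chart of the Lagrangian Grassmannian, some entry of $\sigma_z(t_i)|_{\ell_i}$ is a nonzero polynomial in $\ell_i$. At a zero of this polynomial, one of its derivatives of order at least zero vanishes and has nonzero differential in $\ell_i$. The $m'$ equations obtained in this way are independent, since they involve different $\ell_i$. This proves the claim.

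Let $Z'$ be one of these submanifolds. By \eqref{eq:submersion}, the $m'$ conditions $Dg_H(\ell_i)\in\Lcal$ cut out a submanifold of $\Hcal_0\times Z'$ of dimension
\[
\dim\Hcal+\dim\Pcal+m'(d+1)-m'-m'(d+1)=\dim\Hcal-1 .
\]
Its projection to $\Hcal_0$ has measure zero. Taking all $Z'$ and all choices of indices, we see that $g_H$ satisfies (G2) for almost every $H\in\Hcal_0$. Any sufficiently small such $H$ will do.
\end{proof}

\subsection{Bindings cannot leave the hyperbolic set}

For $\eta$ small, the Reeb flow of $\alpha_0$ carries $\Sigma$ through a flow box which lies outside $U'$ and is passed before reaching $\Sigma'$. Insert in it a diffeomorphism $g$ from Lemma~\ref{lem:generic}. Call the new contact form $\alpha_1$, and let $Y_1$ be its Reeb field multiplied by the function $\alpha_0(Y)$. Then $Y_1=Y$ on $U'$, and the passage map of $Y_1$ from $\Sigma$ to $\Sigma'$ is $P\circ g$.

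\begin{prop}\label{prop:noescape}
If $X$ is sufficiently $C^6$-close to $Y_1$ on $N\times D$, then every binding $\iota:B\to M$ of $X$ satisfies $\iota(B)\cap W^u\subset\Lambda$.
\end{prop}

\begin{proof}
Suppose not. Then there are fields $X_\nu\to Y_1$, bindings $\iota_\nu:B_\nu\to M$, and points $y_\nu=\iota_\nu(b_\nu)$ in $W^u\setminus\Lambda$. The forward orbit of $y_\nu$ leaves $U$. Replacing $y_\nu$ by its exit point, we can assume $|u(y_\nu)|=a$.

By Lemma~\ref{lem:dim} there are unit vectors $v_\nu\in T_{b_\nu}\cap E^u$. Apply Lemma~\ref{lem:straight} with errors tending to zero. By (H2) and compactness, after passing to a subsequence, the charts at $y_\nu$, the vectors $v_\nu$ and the polynomials converge to some $z=(\Phi,v,\mathbf p)\in\Pcal$. The $B_\nu$-curves at time zero converge uniformly to $tv$, and their conormal forms converge uniformly to $\mathbf p$.

Slide these curves along $X_\nu$ to $\Sigma'$. The sliding maps converge in $C^1$ to $P\circ g\circ\Pi_z$. We obtain $B_\nu$-curves $d_\nu$ in $\Sigma'$, with conormal forms $\tau_\nu$, such that
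\[
d_\nu\to P\circ g\circ c_z,\qquad \tau_\nu\to(P\circ g)_*\sigma_z
\]
uniformly on $[-\rho,\rho]$.

Fix $i$. On a component of $\Sigma'$ we have $h=\pm au$, and $P$ preserves $h$. So by (G1), the limit curve has $u>0$ at one point of $I_i$ and $u<0$ at another. The $Y$-orbits of these two points leave $U$ through opposite faces. For large $\nu$, the same is true for the $X_\nu$-orbits of the corresponding points of $d_\nu$. By (H4) there is $t_{\nu,i}\in I_i$ with $d_\nu(t_{\nu,i})\in W^s$.

By Lemma~\ref{lem:dim}, the kernel of $\tau_\nu(t_{\nu,i})$ contains a hyperplane of $E^s$. An alternating form whose kernel contains a hyperplane is zero, so
\[
\tau_\nu(t_{\nu,i})|_{E^s}=0 .
\]
Pass to a subsequence with $t_{\nu,i}\to t_i\in I_i$ for every $i$. The time reversal of (H2) gives
\[
g(c_z(t_i))\in\Sigma_0,\qquad (g_*\sigma_z(t_i))|_{\Lcal}=0\qquad(1\leq i\leq m).
\]

Each $\sigma_z(t_i)$ is a limit of decomposable forms, so its square vanishes. On the other hand $\omega\wedge\omega\neq0$, because $n\geq2$. Hence $\sigma_z(t_i)\in\R\omega$ only if $\sigma_z(t_i)=0$, which happens for at most four indices. The remaining indices number at least $m-4>\dim\Pcal$, contradicting (G2).
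\end{proof}

\section{Closed orbits and Birkhoff sections}\label{sec:final}

It remains to deal with bindings which meet $\Lambda$ without leaving it. These do occur: $N\times\{0\}$ itself is tangent to $Y_1$.

Fix a $C^6$-open neighborhood $\Vcal_1$ of $Y_1$, measured on $N\times D$, in which Proposition~\ref{prop:noescape} holds, Lemma~\ref{lem:straight} holds with $\eps=1/100$, and $|u|,|s|\leq\rho/100$ on $\Lambda$. We also require that the orbit segments defining the maps $F_j$ stay in $U$ when the charts are centered on $\Lambda$. This is possible since $\rho\leq a/20$.

\begin{lemma}\label{lem:horizontal}
Let $X\in\Vcal_1$, and let $\iota:B\to M$ be a binding for which $K\coloneqq\iota^{-1}(\Lambda)$ is nonempty. Then:
\begin{enumerate}
\item $\iota(K)=\Lambda$;
\item for $b\in K$, every unit vector $v\in T_b\cap E^u$ satisfies $|u'(v)|\leq1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
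(1) For $b\in K$, Lemma~\ref{lem:dim} gives
\[
T_b=(T_b\cap E^u)\oplus(T_b\cap E^s),
\]
with both summands of dimension $n-1$. So $K$ is a hyperbolic set for the lifted flow on $B$. A small weak unstable manifold of $b$ in $B$ is an $n$-disk. Its image lies in $W^u$, hence in $\Lambda$ by Proposition~\ref{prop:noescape}.

Identify $\Lambda$ with $N$ by (H1). The disk then maps continuously and injectively into a weak unstable leaf of the geodesic flow, which also has dimension $n$. By invariance of domain, its image is open in that leaf. Thus the compact set $\iota(K)$ meets each leaf in a subset which is open and closed in the leaf. Since the leaves are connected and dense, $\iota(K)=\Lambda$.

(2) Apply Lemma~\ref{lem:straight} to $(b,v)$ and put $x_J=\Phi_0(c_0(\rho))\in\iota(B)$. By part (1) of that lemma, the backward orbit of $x_J$ passes through the curves $\Phi_j\circ c_j$ for $-J\leq j\leq0$, and it stays in $U$ meanwhile. So any limit point $x$ of the $x_J$, as $J\to\infty$, lies in $\iota(B)\cap W^u\subset\Lambda$. By part (2) of the same lemma,
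\[
|u(x)-u(\iota(b))-\rho\,u'(v)|\leq\rho/100 .
\]
Both $x$ and $\iota(b)$ lie in $\Lambda$, where $|u|\leq\rho/100$. Hence $|u'(v)|\leq3/100$.
\end{proof}

Now recall the geodesic $\gamma$ and the parallel field $\mathbf w$ from Lemma~\ref{lem:Q}. View $\gamma$ as a closed orbit of $Y_1$ in $N\times\{0\}$, of minimal period $T$, and fix a point $x$ on it. On $E^u(x)=\R^{n-1}\times\R$, the linearized return map is $e^T$ times the direct sum of the holonomy of $\gamma$ and the identity. In particular, it is multiplication by $e^T$ on the plane $E_0$ spanned by $\mathbf w$ and $\p_u$.

Rotate $E_0$ by the angle $\pi/(2k)$, where $k$ is a large integer, and fix its orthogonal complement in $E^u(x)$. Since $E^u(x)$ and $E^s(x)$ are complementary Lagrangian planes, this extends to a linear symplectic map which preserves both and is generated by a quadratic Hamiltonian. Cut this Hamiltonian off, and insert its time-one map in a fixed small flow box which meets $\gamma$ in a single arc through $x$.

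Call the resulting contact form $\alpha_2$, and let $Y_2$ be its Reeb field multiplied by $\alpha_0(Y)$. As $k\to\infty$ we have $\alpha_2\to\alpha_1$ in $C^\infty$, so we can assume $Y_2\in\Vcal_1$. The curve $\gamma$ is still a closed orbit, and the $k$-th power of its linearized return map acts on $E_0$ as $e^{kT}$ times a quarter turn.

\begin{prop}\label{prop:avoid}
If $X$ is sufficiently $C^6$-close to $Y_2$ on $N\times D$, then no binding of $X$ meets $\Lambda$.
\end{prop}

\begin{proof}
For $X$ close to $Y_2$ we have $X\in\Vcal_1$, and $\gamma$ persists as a closed orbit in $\Lambda$ through a point $x_X$ near $x$. Choose a $2$-plane $E_X\subset E^u(x_X)$ close to $E_0$. By continuity, every unit vector $v\in E_X$ with $|u'(v)|\leq1/10$ is taken, after $k$ periods and normalization, to a vector $\bar v$ with $|u'(\bar v)|\geq1/2$.

Suppose a binding meets $\Lambda$. By Lemma~\ref{lem:horizontal}(1), $x_X=\iota(b)$ for some $b$. The hyperplane $T_b\cap E^u$ of $E^u$ contains a unit vector $v\in E_X$, and $|u'(v)|\leq1/10$ by Lemma~\ref{lem:horizontal}(2). Follow the lifted flow from $b$ for $k$ periods, arriving at a point $\bar b\in K$. Then $\bar v\in T_{\bar b}\cap E^u$, which contradicts Lemma~\ref{lem:horizontal}(2) at $\bar b$.
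\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $X$ be as in Proposition~\ref{prop:avoid}. The map
\[
\R/T\mathbb Z\times[0,\pi]\to N,\qquad(t,\theta)\mapsto\cos\theta\,\dot\gamma(t)+\sin\theta\,\mathbf w(t),
\]
is an annulus whose oriented boundary is the sum of two closed orbits of the geodesic flow, namely the lifts of $\gamma$ and of its reverse. By (H1), it gives an annulus in $\Lambda$ bounded by two closed orbits of $X$ with their flow orientations. By Proposition~\ref{prop:avoid}, this annulus misses every binding.

Suppose $\iota:S\to M$ is a Birkhoff section, and coorient its interior by $X$. The annulus misses $\iota(\p S)$, so its boundary has intersection number zero with $S$. But both boundary orbits meet $S$, and every intersection is positive. This is a contradiction.

It remains to realize $Y_2$ in the given contact structure. Choose $N\times D\subset O$ by Lemma~\ref{lem:model}. The form $\alpha_2$ equals $\alpha_0$ near $N\times\p D$, and it can be made arbitrarily $C^\infty$-close to $\alpha_0$. By Gray stability, there is a diffeomorphism $\Psi$, supported in the interior of $N\times D$, such that $\Psi^*\alpha_2=f_0\alpha_0$ with $f_0$ close to $1$. Taking $\kappa$ in (M3) close to $1$ as well, we can extend $f_0/\kappa$ to a positive function $f$ on $M$ with $|f-1|<\eps$ and with $f-1$ compactly supported in $O$.

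On $N\times D$ we then have $f\alpha=c\,\Psi^*\alpha_2$. So the Reeb field of $f\alpha$ becomes $Y_2$ there after applying $\Psi$ and multiplying by a fixed positive function. These two operations are continuous in the $C^6$-topology, and they preserve bindings, oriented closed orbits and Birkhoff sections. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Contact forms which are $C^7$-close have $C^6$-close Reeb fields, so (1) follows from Theorem~\ref{thm:main}.

For (2), note that the proof above uses the contact form only on $O$, and constrains $X$ only on a compact subset of $O$. All hypersurfaces in symplectic manifolds of a given dimension are locally equivalent. So near any point of a hypersurface $M$, we can write the symplectic form as $d(r\alpha)$ on $(1-\eps,1+\eps)\times O$, where $M=\{r=1\}$ and $\alpha$ is a contact form on $O$. Replace this piece of $M$ by the graph $\{r=f\}$. This is an arbitrarily $C^0$-small change, and the characteristics of the graph are the Reeb orbits of $f\alpha$. On any $C^7$-close hypersurface the characteristics are generated by a $C^6$-close vector field, which therefore has no Birkhoff section.
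\end{proof}

\end{document}
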